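\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Division fields of elliptic curves]{A lower bound for the degrees of division fields of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a number field over which some elliptic curve has all of its $p$-torsion has degree $\gg p^{8/5-\eps}$, and deduce that for large primes $p$ the cyclotomic field $\QQ(\mu_p)$ is never such a field.
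\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $p$ be a prime and let $E$ be an elliptic curve over a number field $K$. If all the points of order $p$ on $E$ are $K$-rational, then the Weil pairing shows that $K$ contains $\QQ(\mu_p)$, so that $[K:\QQ]\geq p-1$. We improve this estimate by a power of $p$, with no hypothesis on $E$ or $K$:

\begin{theorem}\label{main}
For every $\eps>0$ there is a constant $c(\eps)>0$ such that, if $p$ is a prime and $E$ is an elliptic curve over a number field $K$ with $E[p]\subseteq E(K)$, then
\[
[K:\QQ]\geq c(\eps)\,p^{8/5-\eps}.
\]
\end{theorem}

\begin{corollary}\label{cyclo}
There are only finitely many primes $p$ for which some elliptic curve over $\QQ(\mu_p)$ has all of its $p$-torsion rational over $\QQ(\mu_p)$.
\end{corollary}

We describe the earlier work on this problem before turning to the method.

\medskip

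For $p=2,3,5$ the modular curve $X(p)$ has genus zero, and such curves exist. The question of whether they exist for larger $p$ was studied by L.~Merel \cite{Merel01}. With the help of an appendix by Kowalski and Michel, he showed that for large $p$ such a curve has potentially good reduction at $p$, and he gave a criterion that can be tested one prime at a time. Merel and Stein \cite{MS} ruled out all $p$ with $5<p<1000$ except $p=13$, the case $p=7$ being due to Halberstadt. Rebolledo \cite{Reb} ruled out $p=13$. As far as we know, Corollary~\ref{cyclo} was open, and no bound better than $p-1$ was known for general $p$ and $E$. The general bounds for torsion over fields of degree $d$ in \cite{Merel96,Parent99} are exponential in $d$, and give nothing here.

Curves with complex multiplication (CM) show that the exponent in Theorem~\ref{main} cannot exceed $2$. We expect $2$ to be the truth, but we do not reach it. We have also not computed $c(\eps)$, so we do not prove that $2,3,5$ are the only primes in Corollary~\ref{cyclo}.

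\medskip

A point of small degree on $X(p)$ gives, by taking its trace, a rational point of the Jacobian. By Kato's theorem, this rational point is almost annihilated by a sum $\sum T_n/n$ of Hecke operators of length about $p^2$. We show that its Hecke translates are too close to orthogonal, for the N\'eron--Tate pairing, for this to happen.

The pairing is bounded on one side by a form of Mumford's gap principle \cite{Mumford}. For this we adapt Elkies' lower bound for Green's functions \cite[Ch.~VI, \S5]{Lang}, and make it uniform in $p$ by means of Selberg's eigenvalue bound, which was used for the gonality in \cite{Abr}. On the other side it is bounded by an interpolation determinant, in the sense of \cite{Laurent}, on a product of two elliptic curves. To keep the height of this determinant small we use Baker's basis of products of iterates \cite[\S2.2]{Baker}, for the duplication map. The resulting inequality is an arithmetic counterpart of the volume estimates used in \cite{BT}. Related ideas appear in \cite{Parent18} (N\'eron--Tate heights and the winding quotient), \cite{DS} (Hecke operators annihilating the Mordell--Weil group), and \cite{VdK} (analytic study of Hecke translates of the winding element).

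\subsection{Definition and properties of the pairing on $X(p)$}

From now on $p$ is large. Let $X$ be the smooth projective curve over $\QQ$ whose non-cuspidal points are the isomorphism classes of pairs $x=(E,\alpha)$, where $\alpha:\FF_p^2\to E[p]$ is an isomorphism. Over $\Qbar$ it has $p-1$ components, distinguished by the Weil pairing $\zeta(x)$ of the basis $\alpha$. We write $X_x$ for the component containing $x$. On each component, $j$ is a Galois cover of $\mathbb P^1$ with group $G=\mathrm{PSL}_2(\FF_p)$, of order $V=(p^3-p)/2$.

For $n$ and $a$ prime to $p$, put $\delta_ax=(E,a\alpha)$ and $T_nx=\sum_C(E/C,\alpha\bmod C)$, where $C$ runs over the subgroups of order $n$. These correspondences are defined over $\QQ$ and commute. The correspondence $T_n$ has degree $\sigma(n)$ and raises $\zeta$ to the $n$th power. For primes $\ell\neq p$ we have
\begin{equation}\label{hecke}
T_n^t=\delta_n^{-1}T_n,\qquad T_\ell T_n=T_{\ell n}+\ell\,\delta_\ell T_{n/\ell},
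\end{equation}
where $t$ denotes the transpose and $T_{n/\ell}=0$ if $\ell\nmid n$. If $E$ has no CM, the isogenies from $E$ to a given curve are the multiples of one cyclic isogeny. In that case $T_nx$ is reduced, and $T_nx$ and $T_{n'}x$ are disjoint for $n<n'<p^2/4$.

Let $J=\operatorname{Pic}^0X$. A divisor $u=\sum u(z)z$ with real coefficients defines a class in $J(\Qbar)\otimes\RR$, after we subtract a multiple of $j^*(\infty)$ on each component. We write $\la u,u'\ra$ for the N\'eron--Tate pairing of two such classes, and $\|u\|^2=\la u,u\ra$. The pairing is positive semidefinite and Galois invariant, different components are orthogonal, and the adjoint of a correspondence is its transpose. The fibres of $j$ have class zero.

\medskip

The symbol $\sum_v$ denotes a sum over the places of a sufficiently large number field $F$, with weights $[F_v:\QQ_v]/[F:\QQ]$. Let $\eta_v$ be $1$ if $v$ is archimedean and $0$ otherwise. Put $h_v(x)=\frac12\log(1+|j(x)|_v^2)$ in the first case and $h_v(x)=\log^+|j(x)|_v$ in the second, and let $h=\sum_vh_v$. Comparison with the Faltings height shows that
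\begin{equation}\label{isog}
h(z)\ll h(x)+\log n+1\qquad(z\in T_nx).
\end{equation}

On the $j$-line, take the Fubini--Study probability measure if $v$ is archimedean, and the Dirac mass at the Gauss point otherwise. Let $\nu_v$ be $1/V$ times its pullback to the complex or Berkovich analytification of a component of $X$. Let $g_v(x,y)$ be the symmetric Green's function of $\nu_v$, so that $dd^cg_v(\cdot,y)$ is $\nu_v$ minus the Dirac mass at $y$, and $\int g_v(\cdot,y)\,d\nu_v=0$ (see \cite{Lang,Thuillier,Zhang}). For a nonzero rational function $f$ on the component we have
\begin{equation}\label{PL}
\log|f(x)|_v=\int\log|f|_v\,d\nu_v-\sum_z\operatorname{ord}_z(f)\,g_v(x,z).
\end{equation}
Comparing Laplacians and mean values also gives
\begin{equation}\label{fibre}
\begin{split}
\sum_{z\in j^*(\infty)}g_v(x,z)&=h_v(x)-\tfrac12\eta_v,\\
\sum_{\gamma\in G}g_v(x,\gamma y)&=-\log|j(x)-j(y)|_v+h_v(x)+h_v(y)-\tfrac12\eta_v.
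\end{split}
\end{equation}

For disjoint divisors of degree zero, $\sum_vg_v$ is minus the N\'eron--Tate pairing, by the Faltings--Hriljac formula \cite{Lang,Zhang}. Thus $\Phi(x,y)=\la x,y\ra+\sum_vg_v(x,y)$ satisfies $\Phi(x,y)=\Phi(x,y')+\Phi(x',y)-\Phi(x',y')$. Average this identity as $x'$ and $y'$ run over two general fibres of $j$, and use \eqref{fibre} and the product formula. For distinct non-cuspidal points $x,y$ of the same component, we obtain
\begin{equation}\label{mumford}
\la x,y\ra=\frac{h(x)+h(y)-\frac12}{V}-\sum_vg_v(x,y).
\end{equation}

\subsection{The Mordell--Weil group of $J$}

We need the following consequence of Kato's theorem.

\begin{theorem}\label{kato}
Every system of eigenvalues of the $T_n$, $p\nmid n$, on $J(\QQ)\otimes\CC$ is given by the coefficients $a_n(f)$ of a weight two newform $f$ with $L(f,1)=0$. Either $f$ has level $p$, or it has level $p^2$ and $a_p(f)=0$.
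\end{theorem}

Indeed, the systems of eigenvalues on the differentials of $X$ come from the newforms whose automorphic representation has a vector fixed by the principal congruence subgroup of level $p$. These newforms are of the two kinds stated. By the Eichler--Shimura congruence and Faltings' isogeny theorem, the factor of $J$ belonging to the Galois orbit of $f$ is isogenous over $\QQ$ to a power of Shimura's abelian variety $A_f$. If $L(f,1)\neq0$, then the same is true of all conjugates of $f$ \cite{Shimura}, and $A_f(\QQ)$ is finite by \cite[Corollary 14.3]{Kato}.

\section{Discussion and proof of the height estimates}

\subsection{Three estimates}

The implied constants in this section are absolute. The first estimate says that the Green's functions are almost nonnegative.

\begin{proposition}\label{green}
We have $g_v\geq-c_v/V$, where $c_v=0$ for $v\nmid p\infty$, and $c_v$ is an absolute constant times $\log p$ for $v\mid p\infty$.
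\end{proposition}

For distinct points of the same component, we may therefore define
\[
B(x,z)=\sum_v\bigl(g_v(x,z)+c_v/V\bigr)\geq0.
\]
For a divisor $u$, we put $B(x,u)=\sum u(z)B(x,z)$, the sum being over the points $z\neq x$ of $X_x$. A non-cuspidal point of $X$ is called \emph{non-CM} if its elliptic curve has no CM.

\begin{proposition}\label{norm}
If $x$ is a non-CM point, then $h(x)+\log p\ll\|x\|^2\log p$.
\end{proposition}

The third estimate bounds $B$ from above along many Hecke correspondences at once.

\begin{theorem}\label{det}
Let $x=(E,\alpha)$ and $y=(E',\alpha')$ be non-CM points, and let
\[
\Gamma=\{(\alpha e,\alpha'e):e\in\FF_p^2\}\subset E\times E'.
\]
Let $t\geq4$ and $L\geq1$ be powers of $4$ with $16Lt^2<p^2$. Suppose that no elliptic curve $Z\subset E\times E'$ containing $\Gamma$ has $\deg(Z\to E)\leq4Lt$ and $\deg(Z\to E')\leq4t$. Then
\[
\sum_{n\leq L,\ p\nmid n}B(x,T_ny)\ll\frac{\log p}{t}\bigl(h(x)+h(y)+\log p\bigr).
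\]
\end{theorem}

\subsection{Proof of Proposition~\ref{green}}

If $v\nmid p\infty$, the component has a smooth model which is finite over the $j$-line \cite{KM}. Then $\nu_v$ is the Dirac mass at the generic point of the special fibre, and $g_v(x,y)\geq0$ is the intersection multiplicity of $x$ and $y$.

Suppose that $v\mid p$. By \cite[Theorem 13.7.6]{KM}, the special fibre over $\ZZ_p[\mu_p]$ consists of $p+1$ geometrically irreducible Igusa curves, indexed by the lines $C\subset\FF_p^2$. So $\nu_v$ is the uniform measure on $p+1$ points $\xi_C$, which $G$ permutes doubly transitively. Hence there is a number $\rho$ with
\[
g_v(\xi_C,\xi_{C'})=-\rho\quad(C\neq C'),\qquad g_v(\xi_C,\xi_C)=p\rho.
\]
Each of the $(p-1)/2$ cusps at which $\alpha(C)=\mu_p$ lies in a Tate disc $|q^{1/p}|<1$ with boundary point $\xi_C$. It may thus be replaced by $\xi_C$ in $g_v(\xi_{C'},\cdot)$, for any $C'$.

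Fix $C$, and let $f$ be the modular unit whose expansion at these cusps is $\Delta(q^p)/\Delta(q)$. At the other cusps it is $p^{-12}\Delta(q^{1/p})/\Delta(q)$. Its orders are $p(p-1)$ and $-(p-1)$ respectively, and $|f(\xi_C)|_v=1$ while $|f(\xi_{C'})|_v=p^{12}$ for $C'\neq C$. Subtracting \eqref{PL} at these two points gives
\[
12\log p=\tfrac12(p^2-1)^2\rho.
\]
Away from the $\xi_C$, the function $g_v$ is superharmonic in each variable. By the minimum principle, $g_v\geq-\rho$, and $0<\rho\ll(\log p)/V$.

Finally, suppose that $v$ is archimedean. Put $\nu=V\nu_v$, and let $\mathcal L$ be the operator on $L^2(\nu)$ defined by $-dd^c\phi=(\mathcal L\phi)\nu$. The measure $\nu$ is at most an absolute constant times the hyperbolic measure, and the Dirichlet integral is conformally invariant. So Selberg's bound $\lambda_1\geq3/16$ \cite{Selberg} shows that the nonzero eigenvalues of $\mathcal L$ exceed an absolute constant $\kappa>0$.

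Let $P_k(x,y)$ be the kernel of $(1+\mathcal L)^{-k}$. It is nonnegative by the maximum principle. The sum $\sum_{\gamma\in G}P_1(x,\gamma y)$ is the corresponding kernel on the round sphere, which has only a logarithmic singularity. Therefore $\int P_1(x,y)^2\,d\nu(y)\ll1$, and
\[
|P_k(x,y)-1/V|\ll(1+\kappa)^{-k}\qquad(k\geq2).
\]
Now $g_v=\sum_{k\geq1}(P_k-1/V)$, by the spectral theorem. The first $O(\log V)$ terms are each at least $-1/V$, and the remaining ones add up to $O(1/V)$. \qed

\subsection{Proof of Proposition~\ref{norm}}

Write $h=h(x)$ and $j=j(x)$. It suffices to prove the two inequalities
\begin{equation}\label{two}
\|x\|^2\geq h/7-O(\log p),\qquad 3\|x\|^2\geq\log2-O\bigl((h+\log p)/V\bigr).
\end{equation}

For the first, let $\iota$ be an analytic map from a disc $|s|<r$ to $X_x$, on which one of $j$, $j-1728$, $1/j$ has absolute value less than $1$. In the non-archimedean case, $g_v(\iota(\cdot),\iota(s'))+c_v/V$ is nonnegative and superharmonic, with a pole at $s'$. It therefore dominates the Green's function of the disc. In the archimedean case the same is true after adding a function of size $O(1/V)$ to cancel $\nu_v$. Suppose that $x=\iota(s)$, and that some $\gamma\in G$ of order $e$ acts on the disc by a rotation of order $e$. Summing the Green's function of the disc over the rotations, and using Proposition~\ref{green} for the other elements of $G$, we get
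\begin{equation}\label{disc}
\sum_{\gamma'\in G\smallsetminus\{1\}}g_v(x,\gamma'x)\geq(e-1)\log(r/|s|_v)-\eta_v\log e-O(c_v).
\end{equation}

We use three kinds of discs. Near $j=\infty$ we take the Tate curve, with $s=q^{1/p}$ and $e=p$. Here $r=1$, or $r=\exp(-4\pi/p)$ if $v$ is archimedean. Near $j=0$ and $j=1728$ we take the families
\[
w^2=u^3+su+1\quad(e=3),\qquad w^2=u^3+u+s\quad(e=2),
\]
whose $j$-invariants are $6912s^3/(4s^3+27)$ and $1728-46656s^2/(4+27s^2)$. The rotation comes from the extra automorphism at $s=0$. A level structure at $s=0$ extends over $|s|<r$ in the following cases:
\begin{itemize}
\item if $v\nmid6p\infty$, with $r=1$, since the $p$-torsion is \'etale;
\item if $v\mid6\infty$, with $r$ a small absolute constant, since the family is then smooth over the disc, and has potentially good reduction there when $v$ is finite;
\item if $v\mid p$, with $r=|p|_v^2$, since multiplication by $p$ in the formal group can be inverted on the disc of that radius.
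\end{itemize}
Applying \eqref{disc} when $x$ lies in such a disc, and Proposition~\ref{green} otherwise, we find that the left side of \eqref{disc} is at least
\[
\bigl(1-\tfrac1p\bigr)\log^+|j|_v+\tfrac23\log^+|j|_v^{-1}+\tfrac12\log^+|j-1728|_v^{-1}-c_v',
\]
where $\sum_vc_v'\ll\log p$. Since $\sum_{\gamma\in G}\gamma x$ has class zero, \eqref{mumford} gives
\[
\|x\|^2=-\sum_{\gamma\neq1}\la x,\gamma x\ra\geq\Bigl(\frac{13}6-\frac1p-2\Bigr)h-O(\log p).
\]
This proves the first inequality.

For the second, write $T_2^tT_2=3+\Theta$, where $\Theta$ is an effective correspondence of degree $6$ made of cyclic $4$-isogenies. Then $x\notin\Theta x$. Modulo $2$ we have the Eichler--Shimura congruence $T_2=\Fr+\delta_2\Fr^t$, and so
\[
\Theta=1+\delta_2^{-1}\Fr^2+\delta_2(\Fr^t)^2.
\]
Thus on the square of the smooth model over $\ZZ_2$, a local equation of $\Theta$ restricts to a multiple of $2$ on the diagonal. Evaluating it at $(x,x)$ shows that $\sum_{z\in\Theta x}g_v(x,z)\geq\log2$ for every $v\mid2$. By \eqref{isog}, \eqref{mumford} and Proposition~\ref{green},
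\[
0\leq\|T_2x\|^2=3\|x\|^2+\la x,\Theta x\ra\leq3\|x\|^2-\log2+O\bigl((h+\log p)/V\bigr).\qed
\]

\subsection{Proof of Theorem~\ref{det}}

The proof goes as follows. We form a nonzero determinant by evaluating polynomials in two variables at the points of $\Gamma$. Letting $x$ vary, we obtain a function of small height on $X_x$. This function vanishes to high order on each $T_ny$, and the product formula finishes the argument.

Choose short Weierstrass equations for $E$ and $E'$, and let $\wp$ and $\wp'$ be the abscissas. Put $r=Lt^2$, and let $\mathcal P$ be the $r$-dimensional space of polynomials of degree less than $t$ in $\wp$ and less than $Lt$ in $\wp'$.

\begin{lemma}\label{zero}
No nonzero element of $\mathcal P$ vanishes at all nonzero points of $\Gamma$.
\end{lemma}

\begin{proof}
Such an element would define an effective divisor $\cD$ in the class of $2t(0\times E')+2Lt(E\times0)$ containing $\Gamma$. (It contains the origin because it contains $0\times E'$.) We have $\cD^2=8r<p^2$, and every translate of $\cD$ by $\Gamma$ contains $\Gamma$.

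If each component $C$ of $\cD$ failed to lie in some such translate, we would have $|C\cap\Gamma|\leq C\cdot\cD$ for all $C$, and hence $p^2\leq\cD^2$. So there is a component $C$ for which the reduced curve $C'=C+\Gamma$ lies in $\cD$. This curve is a pullback from $(E\times E')/\Gamma$, so $p^2$ divides $(C')^2$. Effective divisors on an abelian surface are nef, so $0\leq(C')^2\leq\cD^2<p^2$. It follows that $C^2=0$, and $C$ is a translate of an elliptic curve $Z$.

Let $m_1,m_2$ be the degrees of $Z$ over $E$ and $E'$. Then
\[
[\Gamma:\Gamma\cap Z]\,(2tm_1+2Ltm_2)=C'\cdot\cD\leq8Lt^2.
\]
If $m_2=0$ the index is $p^2$, which is impossible. If $m_2\geq1$ the index is at most $4t<p$, so it is $1$. Thus $\Gamma\subset Z$, $m_1\leq4Lt$ and $m_2\leq4t$, contrary to hypothesis.
\end{proof}

Next we choose the basis, following \cite[\S2.2]{Baker}. Write $t=4^a$. For $0\leq i<t$ with base $4$ digits $i_0,\dots,i_{a-1}$, put
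\[
\beta_i(P)=\wp(P)^{i_0}\wp(2P)^{i_1}\cdots\wp(2^{a-1}P)^{i_{a-1}}.
\]
Since $1,\wp,\wp^2,\wp^3$ is a basis of $\Qbar(\wp)$ over $\Qbar(\wp\circ[2])$, induction on $a$ shows that the $\beta_i$ are linearly independent. Let $H=\prod_{k<a}\psi_{2^k}^6$, where the $\psi_m$ are the division polynomials. Then $H\beta_i$ is a polynomial in $\wp$ of degree at most $3\sum_{k<a}4^k=t-1$, and $H$ does not vanish at points of order $p$. Define $\beta'_{i'}$, for $0\leq i'<Lt$, and $H'$ in the same way on $E'$. The products $HH'\beta_i\beta'_{i'}$ form a basis of $\mathcal P$.

By Lemma~\ref{zero}, there is a set $I$ of $r$ nonzero vectors in $\FF_p^2$ such that
\[
\mathfrak d=\det\bigl(\beta_i(\alpha e)\,\beta'_{i'}(\alpha'e)\bigr)_{e\in I,\ (i,i')}\neq0.
\]
Every term of this determinant is a product of $k_1$ abscissas on $E$ and $k_2$ abscissas on $E'$, for fixed integers $k_1,k_2\ll r\log p$. Keep $y$ and $I$ fixed, and let $x$ vary. Then
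\[
f=\mathfrak d^6\,\Delta(E)^{-k_1}\Delta(E')^{-k_2}
\]
is a rational function on $X_x$, regular away from the cusps, with $f(x)\neq0$.

Let $P$ have order $p$ on the curve $w^2=u^3+a_4u+a_6$, and put $m=\max(|a_4|_v^{1/2},|a_6|_v^{1/3})$. At a finite place, the division polynomial gives $|\wp(P)|_v\leq|p|_v^{-1}m$. At an infinite place, the lattice expansion of $\wp$ gives $|\wp(P)|_v\ll p^2m$. Hence
\[
6\log|\wp(P)|_v-\log|\Delta|_v\leq h_v+c_v'',\qquad\text{with}\quad\sum_vc''_v\ll\log p.
\]
By Hadamard's inequality, $\log|f|_v\leq k_1h_v+b_v$ on $X_x$, where
\[
b_v=k_2h_v(y)+(k_1+k_2)c_v''+3\eta_vr\log r.
\]
In particular $Z_f=\operatorname{div}f+k_1j^*(\infty)$ is effective, of degree $k_1V$. By \eqref{PL} and \eqref{fibre},
\[
\sum_{z\in Z_f}g_v(x,z)\leq k_1h_v(x)+b_v-\log|f(x)|_v.
\]
Summing over $v$ and using the product formula, we get
\begin{equation}\label{upper}
B(x,Z_f)\ll r\log p\,\bigl(h(x)+h(y)+\log p\bigr).
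\end{equation}

Now let $z\in T_ny\cap X_x$ with $n\leq L$. The isogeny from $E'$ to the curve at $z$ is given on abscissas by $\wp=U(\wp')/U_0(\wp')$, with $U$ and $U_0$ of degree at most $n$. Let $s$ be a local parameter at $z$, and choose a Weierstrass equation depending holomorphically on $s$. The polynomial $\Psi=U_0(\wp')\wp-U(\wp')$ takes a value divisible by $s$ at each of the $r$ points.

Up to a unit at $s=0$, we may compute $\mathfrak d$ in any fixed basis of $\mathcal P$. We choose one adapted to the filtration by powers of $\Psi$. The multiples of $\Psi^k$ in $\mathcal P$ form a space of dimension $(t-k)(Lt-kn)\geq L(t-k)^2$. Therefore
\[
\operatorname{ord}_zf\geq6L\sum_{k=1}^{t-1}(t-k)^2\geq rt.
\]
The divisors $T_ny$ with $n\leq L$ are reduced and disjoint, and $B\geq0$. So $rt\sum_{n\leq L}B(x,T_ny)\leq B(x,Z_f)$, and the theorem follows from \eqref{upper}. \qed

\section{Proof of the main result}

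Fix $0<\eps<1/100$. Implied constants may now depend on $\eps$, and $o(1)$ refers to $p\to\infty$. It is enough to derive a contradiction, for large $p$, from the assumptions $E[p]\subseteq E(K)$ and $[K:\QQ]\leq p^{8/5-2\eps}$. Since $|E(K)_{\rm tors}|\ll[K:\QQ]\log\log[K:\QQ]$ for CM curves \cite{CP}, the curve $E$ has no CM. So $X$ has a non-CM point $x=(E,\alpha)$ of degree
\[
d\leq p^{8/5-2\eps}.
\]
Let $Q$ be the product of the primes up to $\frac\eps4\log p$, so that $Q\leq p^{\eps/3}$. \emph{The indices $n,n'$ of Hecke operators are from now on prime to $pQ$.}

\subsection{Isogenous conjugates}

Some care is needed if $E$ is isogenous to its conjugates. Let $\cG$ be the group of all $\tau\in\operatorname{Gal}(\Qbar/\QQ)$ such that some isogeny $E\to\tau E$ of degree prime to $p$ carries $\alpha$ to a multiple of $\tau\alpha$.

We normalize $x$ as in \cite{Elkies}. The curves related to $E$ by isogenies of degree prime to $p$ are the vertices of a restricted product of trees, one for each prime $\ell\neq p$, and $\cG$ acts on each tree with finite orbits. In each tree it fixes the centre of the orbit of $E$, which is a vertex or an edge. Choose this vertex, or an end of this edge. These choices define a curve isogenous to $E$, to which we transport $\alpha$. The stabilizer of $x$ fixes a vertex of each tree, so it inverts no edge, and it fixes the new point.

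We replace $x$ by the new point; this does not change $\cG$ or increase $d$. For $\tau\in\cG$, the cyclic isogeny $E\to\tau E$ now has squarefree degree $w(\tau)$, namely the product of the primes at which $\tau$ inverts an edge. The map $w:\cG\to\QQ^*/\QQ^{*2}$ is a homomorphism, and $w(\tau)$ determines $j(\tau E)$.

Let $D$ be the Galois orbit of $x$, regarded also as a divisor. It has $d/(p-1)$ points on each component. Put $D_0=\cG x$ and $D^*=\bigcup_a\delta_aD$. Let $\cN$ be the set of positive integers prime to $pQ$ whose class modulo squares lies in $w(\cG)$. We write $\omega(n)$ for the number of primes dividing $n$.

\begin{lemma}\label{conj}
\begin{itemize}
\item[(a)] $|D_0|\ll d/p$.
\item[(b)] Given $y\in D^*$ and $n,n'$, there is at most one $y'\in D^*$ such that $T_ny$ and $T_{n'}y'$ meet. If it exists, then $nn'\in\cN$, and the two divisors have at most $\sigma(\gcd(n,n'))$ points in common.
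\item[(c)] $\sum_{n\in\cN,\,n>1}2^{\omega(n)}/n=o(1)$.
\item[(d)] $\sum_{n\leq p^3,\ mn\in\cN}n^{-1/2}\leq p^{o(1)}$, uniformly in $m$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $F\subseteq F_0$ be the fixed fields of $\cG$ and $\ker w$. Then $E$ has a model over $F_0$, on whose $p$-torsion the Galois group acts by scalars. Complete $F_0$ at a place above $p$, and make an extension of degree at most $6$ over which $E$ is semistable. We claim that the absolute ramification index $e$ is now at least $p-1$.

In the multiplicative case, inertia acts on $E[p]$ through the cyclotomic and the trivial character. These must agree, so $e\geq p-1$. In the case of good reduction, suppose that $e<p-1$. By Raynaud's theorem \cite{Raynaud}, a finite flat group scheme killed by $p$ is then determined by its generic fibre. So the group scheme $E[p]$ is the square of a group scheme of order $p$. This is impossible, since the Lie algebra of its special fibre has dimension $1$.

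The extension $F_0/F$ is multiquadratic, so its ramification indices above $p$ are at most $2$. Hence $[F:\QQ]\geq(p-1)/12$, and $|D_0|=d/[F:\QQ]\ll d/p$.

(b) By symmetry we may take $y=x$. A common point gives a quasi-isogeny from $E$ to the curve at $y'$, of degree $n/n'$, which respects the level structures. So $y'=\delta_a\tau x$ with $\tau\in\cG$, and $w(\tau)$ is the class of $nn'$. This determines the curve at $y'$. The degree determines the quasi-isogeny up to sign, and hence determines $y'$. Finally, a point of $T_ny$ is determined by its curve. These curves form a product, over the primes $\ell$, of sets of $\sigma(\ell^{\operatorname{ord}_\ell n})$ vertices of the trees. This gives the last assertion.

(c), (d) The classes of the elements of $\cN$ form an $\FF_2$-vector space of dimension at most $\log_2d$. Choose a set $\Pi$ of $O(\log p)$ primes, not dividing $pQ$, such that a class in this space is determined by its valuations at $\Pi$. Write $n=b^2w$ with $w$ squarefree, and let $\tilde n$ be $b^2$ times the product of the primes of $\Pi$ dividing $w$. Then $\tilde n\mid n$, and $n\mapsto\tilde n$ is injective on each set $\{n:mn\in\cN\}$. It follows that
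\[
\sum_{n\in\cN}\frac{2^{\omega(n)}}n\leq\prod_{\ell\in\Pi}\bigl(1+O(\ell^{-1})\bigr)\prod_{\ell\nmid Q}\bigl(1+O(\ell^{-2})\bigr).
\]
Here $\sum_{\ell\in\Pi}1/\ell=o(1)$. For $\ell\leq\log p\log\log p$ this follows from Mertens' theorem, and for larger $\ell$ from $|\Pi|\ll\log p$. This proves (c). Similarly, the sum in (d) is $\ll\log p\prod_{\ell\in\Pi}(1+\ell^{-1/2})\leq\exp(O(\sqrt{\log p}))$.
\end{proof}

Put $\lambda=\|x\|^2$ and $\Lambda=h(x)+\log p$. By Proposition~\ref{norm},
\[
0<\Lambda\ll\lambda\log p.
\]
Every point of $D^*$ has the same norm and height as $x$. Let $y\in D^*$, and let $u$ be an effective real divisor whose points are obtained from $D^*$ by isogenies of degree at most $p^4$. By \eqref{isog} and \eqref{mumford},
\begin{equation}\label{basic}
\la y,u\ra=\lambda\,u(y)-B(y,u)+O\bigl(\Lambda p^{-3}\deg(u|_{X_y})\bigr).
\end{equation}

Call $n$ \emph{rough} if it has no prime factor $\leq p^{1/5}$. In particular, $1$ is rough.

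\begin{lemma}\label{hodge}
Let $u=\sum c_{y,n}T_ny/n$, where $y\in D^*$, $n\leq p^2$ is rough, and $0\leq c_{y,n}\leq2$. Then
\[
\|u\|^2\leq\lambda\sum_{y,n}\frac{c_{y,n}(c_{y,n}+o(1))}{n}+O\Bigl(\Lambda p^{-3}\sum_{X'}\deg(u|_{X'})^2\Bigr),
\]
where $X'$ runs over the components of $X$.
\end{lemma}

\begin{proof}
We have $\la T_ny,T_{n'}y'\ra=\la y,T_n^tT_{n'}y'\ra$. The multiplicity of $y$ in $T_n^tT_{n'}y'$ is $|T_ny\cap T_{n'}y'|$. By \eqref{basic} and $B\geq0$, it suffices to bound
\[
\sum c_{y,n}c_{y',n'}\frac{|T_ny\cap T_{n'}y'|}{nn'}.
\]
A rough integer $n\leq p^2$ has $O(1)$ divisors and satisfies $\sigma(n)=(1+o(1))n$. If $n'=n$, then only $y'=y$ contributes, by Lemma~\ref{conj}(b), and we get the main term.

For the other terms we may assume by symmetry that $n'\nmid n$. Write $n=gm$ and $n'=gm'$ with $g=\gcd(n,n')$. Then $m'>p^{1/5}$ and $mm'\in\cN$. By Lemma~\ref{conj}(b) and (d), the total for a fixed $(y,n)$ is
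\[
\ll\frac{c_{y,n}}n\sum_{m\mid n}\sum_{m'}\frac1{m'}\leq\frac{c_{y,n}}n\,p^{-1/10+o(1)}.\qedhere
\]
\end{proof}

\subsection{A relation among the Hecke translates}

Fix a smooth non-increasing function $W$ which is $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. Put $M=p^{2+\eps}$. For $N>0$ and primes $\ell\nmid pQ$, put
\[
R(N)=\sum_n\frac{W(n/N)}n\,T_n,\qquad U_\ell(N)=\sum_n\frac{W(n/N)}n\,T_{\ell n}.
\]
By \eqref{hecke},
\begin{equation}\label{RU}
T_\ell R(N)=U_\ell(N)+\delta_\ell R(N/\ell).
\end{equation}

\begin{lemma}\label{afe}
If $N\geq M$, then $\|R(N)D\|\leq p^{-10}\|D\|$.
\end{lemma}

\begin{proof}
The class of $D$ lies in $J(\QQ)\otimes\RR$, on which the $T_n$ are commuting normal operators. By Theorem~\ref{kato}, each eigenvalue of $R(N)$ has the form
\[
\sum_n\frac{a_n(f)}nW(n/N)=\frac1{2\pi i}\int_{(1)}L^\flat(f,1+s)\widetilde W(s)N^s\,ds,
\]
where $L(f,1)=0$. Here $L^\flat$ is the $L$-function without its Euler factors at the primes dividing $pQ$. The Mellin transform $\widetilde W$ decays rapidly on vertical lines, and its only pole is a simple one at $s=0$. So the integrand is entire.

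Move the contour to $\operatorname{Re}s=-A$, with $A\geq1$. There the functional equation gives $L(f,1+s)\ll_AN_f^A(1+|s|)^{2A}$, where $N_f$ is the level. Removing the Euler factors at $Q$ costs at most $Q^{2A+1}$. Removing the factor at $p$ costs $O(p^A)$ if $N_f=p$, and nothing if $N_f=p^2$. Thus the eigenvalue is
\[
\ll_AQ\,(p^2Q^2/N)^A\leq Q\,p^{-\eps A/3},
\]
and we take $A$ large.
\end{proof}

Since $B\geq0$, this relation has strong consequences for the terms divisible by a small prime.

\begin{lemma}\label{sieve}
\begin{itemize}
\item[(a)] The sum of $B(x,T_nD)/n$ over all $n\leq M$ which are not rough is $o(\lambda)$.
\item[(b)] There is a number $M_1$ with $p^{9/5+\eps}\leq M_1\leq2p^{9/5+\eps}$ such that $\la x,R(M_1)D\ra\leq o(\lambda)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\ell\leq p^{1/5}$ be a prime not dividing $Q$, let $a\in\FF_p^*$, and put $u=\delta_aU_\ell(\ell M)D$. Since $\|D\|\leq d\sqrt\lambda$ and $T_\ell$ has norm at most $\ell+1$, Lemma~\ref{afe} and \eqref{RU} give $\la x,u\ra\ll p^{-5}\lambda$. The degree of $u$ on $X_x$ is $\ll d\ell^2M/p$. By Lemma~\ref{conj}(b),
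\[
u(x)\leq s_\ell:=\sum_{\ell n\in\cN,\ \ell n\leq p^3}\frac1n.
\]
So \eqref{basic} yields
\begin{equation}\label{Ul}
B\bigl(x,\delta_aU_\ell(\ell M)D\bigr)\leq\lambda s_\ell+O\bigl(\Lambda d\ell^2Mp^{-4}\bigr).
\end{equation}

(a) Take $a=1$, divide by $\ell$, and sum over $\ell$. The left side dominates the sum in question. The right side is at most
\[
\lambda\sum_{n\in\cN}\frac{\omega(n)}n+O\bigl(\Lambda dp^{2/5}Mp^{-4}\bigr).
\]
This is $o(\lambda)$, by Lemma~\ref{conj}(c) and the inequality $dp^{2/5}Mp^{-4}\leq p^{-\eps}$.

(b) By Lemma~\ref{conj}(d), the sum of $s_\ell$ over the primes $\ell$ in $[\frac12p^{1/5},p^{1/5}]$ is at most $p^{1/10+o(1)}$. So $s_\ell=o(1)$ for one of them. Put $M_1=M/\ell$ and $u'=\delta_\ell^{-1}U_\ell(M)D$. By \eqref{RU} with $N=M$, Lemma~\ref{afe}, and \eqref{basic},
\[
\la x,R(M_1)D\ra=-\la x,u'\ra+o(\lambda)\leq B(x,u')+o(\lambda).
\]
Since $W$ is non-increasing, $u'\leq\delta_\ell^{-1}U_\ell(\ell M)D$. Hence $B(x,u')=o(\lambda)$ by \eqref{Ul}.
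\end{proof}

\subsection{Proof of Theorem~\ref{main}}

We contradict Lemma~\ref{sieve}(b) by bounding from below the sum
\begin{equation}\label{Sigma}
\la x,R(M_1)D\ra=\sum_{y\in D}\sum_{n\leq M_1}\frac{W(n/M_1)}n\la x,T_ny\ra.
\end{equation}
For $y\in D$, define $n_y\in\{1,\dots,p-1\}$ by $\zeta(x)=\zeta(y)^{n_y}$. Each value is taken $d/(p-1)$ times, and only the pairs $(y,n)$ with $n\equiv n_y\pmod p$ contribute. The pair $(x,1)$ contributes $\lambda$.

By \eqref{basic}, any set of pairs contributes at least $-\sum B(x,T_ny)/n-o(\lambda)$, since $\Lambda dM_1p^{-4}=o(\lambda)$. In particular, by Lemma~\ref{sieve}(a), the pairs with $n$ not rough contribute at least $-o(\lambda)$. Put
\[
L_1=p^{4/5+3\eps},\qquad L_2=p^{6/5-3\eps}.
\]
We divide the remaining pairs, in which $n$ is rough, into four classes.

\medskip
\emph{Class 1: $y\notin D_0$, and $n\leq L_1$ or $n>L_2$.}
If an elliptic curve $Z$ contains the group $\Gamma$ of Theorem~\ref{det}, then $\Gamma=Z[p]$, and the projections $\pi_1:Z\to E$ and $\pi_2:Z\to E'$ are isogenies of degree prime to $p$. The isogeny $\pi_2\hat\pi_1$ then shows that $y\in D_0$. So Theorem~\ref{det} applies to our $y$, for every power $L\leq4M_1$ of $4$, with $t\asymp p/\sqrt L$. Summing over $L$, we get for every $N\geq1$
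\[
\sum_{N\leq n\leq M_1}\frac{B(x,T_ny)}n\ll\frac{\Lambda\log p}{p\sqrt N}.
\]
Use this with $N=n_y$ for those $y$ with $n_y\leq L_1$, and with $N=L_2$ for all $y$. The sum of $B(x,T_ny)/n$ over the class is
\[
\ll\Lambda\log p\,\Bigl(\frac{d\sqrt{L_1}}{p^2}+\frac d{p\sqrt{L_2}}\Bigr)\ll p^{-\eps/2}\Lambda\log p=o(\lambda).
\]

\medskip
\emph{Class 2: $y\in D_0$, $n\leq L_1$, and $x\notin T_ny$.}
Here $n=n_y$. Let $L$ be the least power of $4$ with $L\geq n$, and $t$ the greatest with $8Lt\leq p$. Suppose that there is a curve $Z$ as in Theorem~\ref{det}, and let $m_i=\deg\pi_i$. The quasi-isogeny $\pi_1\pi_2^{-1}$ carries $\alpha'$ to $\alpha$, so the Weil pairing gives $m_1\equiv nm_2\pmod p$. Both sides lie in $[1,p/2]$, so they are equal, and $\pi_1\pi_2^{-1}$ has degree $n$. It is a rational multiple of an isogeny of squarefree degree, so it is itself an isogeny. Thus $x\in T_ny$, which was excluded.

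So Theorem~\ref{det} applies, and $B(x,T_ny)/n\ll\Lambda(\log p)/p$. By Lemma~\ref{conj}(a), the sum over the class is $o(\lambda)$.

\medskip
\emph{Class 3: $y\in D_0$, and either $n>L_2$, or $1<n\leq L_1$ and $x\in T_ny$.}
Let $u$ be the sum of $W(n/M_1)T_ny/n$ over this class. By Lemma~\ref{conj}(a), (b) and (c), the sum of $1/n$ over the class is
\[
O\bigl(|D_0|(\log p)/p\bigr)+o(1)=o(1).
\]
Also $\deg u\ll|D_0|M_1/p+L_1\ll p^{7/5}$. Lemma~\ref{hodge} gives $\|u\|^2=o(\lambda)$, and so $\la x,u\ra=o(\lambda)$.

\medskip
\emph{Class 4: $L_1<n\leq L_2$.}
Here $W(n/M_1)=1$. Let $S=\sum T_n/n$, summed over the rough $n$ in this range. By Galois invariance, the contribution of the class is
\[
\la x,SD\ra=\frac1d\la D,SD\ra=\frac1{2d}\la D,(S+S^t)D\ra.
\]
By Buchstab's theorem \cite[Ch.~III.6]{Ten}, for $L_1\leq N\leq L_2$ there are at most $(1+o(1))N/\log p^{1/5}$ rough integers up to $N$. Hence, over our range,
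\[
\sum\frac1n\leq\frac{\log(L_2/L_1)}{\log p^{1/5}}+o(1)=2-30\eps+o(1).
\]

Now $(S+S^t)D=\sum T_n(D+\delta_n^{-1}D)/n$. The Galois orbits $D$ and $\delta_n^{-1}D$ are either equal or disjoint. They are equal for at most $2|D_0|$ classes of $n$ modulo $p$. The sum of $1/n$ over these classes is $\ll|D_0|(1/L_1+(\log p)/p)=o(1)$. The degree of $(S+S^t)D$ on each component is $\ll dL_2/p$. The error term in Lemma~\ref{hodge} is therefore $\ll\Lambda d^2L_2^2p^{-4}\leq p^{-8\eps}d\Lambda$, and we obtain
\[
\|(S+S^t)D\|^2\leq\bigl(4-60\eps+o(1)\bigr)d\lambda.
\]
The same lemma, with $n=1$, gives $\|D\|^2\leq(1+o(1))d\lambda$. By the Cauchy--Schwarz inequality,
\[
\la x,SD\ra\geq-\bigl(\sqrt{1-15\eps}+o(1)\bigr)\lambda.
\]

\medskip
Adding up the contributions to \eqref{Sigma}, we find that
\[
\la x,R(M_1)D\ra\geq\bigl(1-\sqrt{1-15\eps}-o(1)\bigr)\lambda.
\]
Since $\lambda>0$, this contradicts Lemma~\ref{sieve}(b) for large $p$, and Theorem~\ref{main} follows. Corollary~\ref{cyclo} is the case $K=\QQ(\mu_p)$, which has degree $p-1$. \qed

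\end{document}
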